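# Peeling for the Klein-Gordon equation on Kerr spacetime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that massive scalar fields on any subextremal Kerr spacetime have a complete asymptotic expansion at projective timelike infinity outside a critical cone, and that generic fields grow exponentially inside it. The speed of this cone is set by superradiance and is always less than three quarters of the speed of light. Down to any positive speed, the expansion is restored by subtracting finitely many growing modes.

*Keywords: Klein-Gordon equation, Kerr spacetime, peeling, timelike infinity, superradiance*

## 1 Introduction

On Minkowski spacetime, the late-time behaviour of a massive field is described completely by a theorem of Hörmander [Hör87]. A solution of $(\Box-\mu^2)\psi=0$ on $\mathbb R^{1+3}$ with Schwartz data is given in the future light cone, up to a Schwartz function, by
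$$\psi=\varrho^{3/2}\big(e^{-i\mu/\varrho}b_++e^{i\mu/\varrho}b_-\big),\qquad \varrho=(t^2-|x|^2)^{-1/2}.\tag{1.1}$$
The amplitudes $b_\pm$ are smooth up to $\varrho=0$. This set is the hyperbolic space of asymptotic velocities, which is the timelike part of the boundary of the projective compactification.

Borthwick and Herfray [BH26] interpret (1.1) as a peeling property in the sense of Penrose [Pen65, MN09], with data living on a line bundle $\mathrm{Ti}$ over this boundary [BCH25]. On projectively compact Ricci-flat manifolds, they recover the leading term of (1.1) under the assumption that an associated field extends continuously, or in a $C^1$ way, to the boundary. They leave open which solutions satisfy this assumption and how to reconstruct the field. They also note that projective compactness fails for many physical spacetimes, since it excludes a mass aspect.

The first spacetime for which one wants answers is Kerr, and there (1.1) cannot hold as it stands. Superradiance produces exponentially growing solutions, as predicted in [ZE79, Det80] and proved for an open set of masses by Shlapentokh-Rothman [Shl14]. The purpose of this paper is to determine what replaces (1.1). We allow all $|a|<M$ and all $\mu>0$, and we assume no symmetry of the field.

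A growing mode behaves like $e^{-i\omega t+ikr}$ with $k^2=\omega^2-\mu^2$. It therefore grows along the ray $r=vt$ exactly when $v<\operatorname{Im}\omega/\operatorname{Im}k$, and we call this ratio its *speed*. For smooth compactly supported data we prove the following.

- Every growing mode has speed less than $3/4$. For each $v_0>0$, only finitely many have speed at least $v_0$, counting all angular momenta together (Theorem 4.1).
- Once these are subtracted, the solution has the form (1.1) at all speeds $v\ge v_0$, uniformly up to null infinity. Here $1/\varrho$ is a logarithmically corrected proper time, and $b_\pm$ are smooth functions of $\varrho$ and $\varrho\log\varrho$. They are $C^1$ at the boundary, which is the regularity assumed in [BH26], and they are not $C^2$ (Theorem 5.1).
- There is a sharp critical speed $v_*<3/4$. Above it every solution peels, and below it generic solutions grow exponentially (Theorem 5.2).
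- The boundary data on an arbitrarily thin band of speeds determine the growing modes and the far field. Conversely, all smooth rapidly decreasing boundary data supported away from zero speed are attained by a solution on the exterior (Theorems 6.1 and 6.2).

Sussman [Sus23] extended (1.1) to short-range perturbations of Minkowski spacetime, a class that contains no other stationary metric. Bekaert, Grigoriev and Markov [BGM26] identify the correction that a mass aspect makes to the exponent in (1.1). For black holes, scattering in the energy space is known on Schwarzschild [Bac94] and for non-superradiant modes on Kerr [Häf03]. Decay on bounded ranges of $r$ is known on Schwarzschild and Reissner–Nordström [PSV23, SV24]. We know of no earlier pointwise asymptotics at timelike infinity for a rotating black hole.

The frequencies of a given speed form a half-ellipse with foci $\pm\mu$. Our proof moves the inverse Laplace transform onto the real axis outside such an ellipse, and passes over the ellipse itself. This avoids the thresholds $\pm\mu$, where stable trapping makes the Fourier transform of the solution unbounded even for $a=0$ [SV24]. Following an instability along rays is a classical idea in plasma physics [Bri64].

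To locate the modes we adapt Whiting's transformation [Whi89, Shl15] to positive mass; see [AGH22, CT22] for the underlying symmetry and [PV26] for its Fourier interpretation. It is remarked in [Shl14], without proof, that real modes with $|\omega|>\mu$ can be excluded in this way. Our estimates at large angular momentum use the red-shift and $r^p$ multipliers of [DR09, DR10], and the observation of [DRS16] that superradiant frequencies are not trapped.

We do not treat the region $r=o(t)$, the extremal case, or data with unbounded support. We also do not decide for which parameters $v_*$ is positive, beyond those covered by [Shl14].

Section 2 fixes notation and Section 3 introduces coordinates near the boundary. Section 4 studies the stationary problem. The asymptotics are proved in Section 5, and Section 6 concerns reconstruction.

## 2 Notations

### 2.1 The Kerr exterior

Fix $M>0$, $|a|<M$ and $\mu>0$, and set
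$$d=\sqrt{M^2-a^2},\quad r_\pm=M\pm d,\quad \Delta=(r-r_+)(r-r_-),\quad \Sigma=r^2+a^2\cos^2\theta,$$
$$z=r-r_-,\qquad \sigma=2d/z.$$
We use ingoing Kerr–Schild coordinates $(t,r,\vartheta)$, with $\vartheta=(\theta,\varphi)\in S^2$. They are related to Boyer–Lindquist coordinates by $dt=dt_{BL}+2Mr\,dr/\Delta$ and $d\varphi=d\varphi_{BL}+a\,dr/\Delta$. In these coordinates,
$$\Sigma\Box=\partial_r\Delta\partial_r+2(2Mr\partial_t+a\partial_\varphi)\partial_r+2M\partial_t-(\Sigma+2Mr)\partial_t^2+\Delta_{S^2}.$$
The level sets of $t$ are spacelike and cross the future horizon $\{\sigma=1\}$.

Unless stated otherwise, a *solution* is a smooth solution of $(\Box-\mu^2)\psi=0$ on $\{t\ge0,\ r\ge r_+\}$ with Cauchy data in $C_c^\infty(\{r\ge r_+\})$. The data need not vanish at the horizon. By the standard energy estimate, solutions propagate at finite speed and each Sobolev norm grows at most exponentially.

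### 2.2 Frequencies

Let $\mathcal D=\{\operatorname{Im}\omega\ge0\}\setminus[-\mu,\mu]$. We parametrise it by
$$\omega=\mu\cosh\zeta,\qquad k=\mu\sinh\zeta,\qquad \zeta=\alpha+i\gamma,\quad \alpha>0,\quad 0\le\gamma\le\pi .$$
The *speed* of $\omega$ is $v(\omega)=\tanh\alpha$. Thus $\operatorname{Im}\omega=v(\omega)\operatorname{Im}k$, and $v(\omega)=k/\omega$ for real $\omega$. Put
$$A=2M\omega,\qquad B=\frac{M(2\omega^2-\mu^2)}{k},\qquad \eta=A+B,\qquad\text{so that}\qquad B\pm A=\frac{M\mu\,e^{\pm2\zeta}}{\sinh\zeta}.$$

A set of frequencies is *admissible* if it is a compact subset of $\mathcal D$, or if it is $\{\omega\in\mathbb R:|\omega|\ge\mu+\epsilon\}$ for some $\epsilon>0$. On such a set, $|k|\gtrsim1$ and $|\operatorname{Im}B|\lesssim\operatorname{Im}k\lesssim1$. Implicit constants may depend on $M,a,\mu$, the admissible set and the number of derivatives, but not on the individual frequency or angular momenta. The exponent $N$ may change from line to line.

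## 3 Geometry near the projective boundary

Along an escaping radial geodesic with proper time $\tau$ and energy $\cosh\alpha$, the mass of the black hole adds logarithms to the flat relations $r=\tau\sinh\alpha$ and $t=\tau\cosh\alpha$. We use the corrected relations to define coordinates $(\tau,\alpha)$:
$$z=\tau\sinh\alpha+\frac{M\log z}{\sinh^2\alpha},\qquad t=\tau\cosh\alpha+2M(1+\coth\alpha)\log z.\tag{3.1}$$
Set
$$\varrho=\frac1\tau,\qquad y=\varrho\log\frac1\varrho,\qquad \delta=\frac{M\log z}{\tau\sinh\alpha}.$$
Given $v_0=\tanh\alpha_0\in(0,1)$ and a large $\tau_0$, consider the regions
$$\mathcal T=\{\tau\ge\tau_0,\ \alpha\ge\alpha_0\},\qquad \mathcal N=\{1\le t\le z+4M\log z+1\}.$$

**Lemma 3.1.** *For $\tau_0$ large, (3.1) defines a chart on $\mathcal T$ in which $z/t=\tanh\alpha\,(1+O(\delta))$. The functions $\delta$ and $\sigma$ are smooth in $(\varrho,y,\alpha)$ up to $\varrho=y=0$, with bounded derivatives. At $\varrho=0$ we have $\sigma=0$ and $\delta=My/\sinh\alpha$. For each $v>v_0$, the regions $\mathcal T$ and $\mathcal N$ cover $\{r\ge vt,\ t\ge1\}$ outside a compact set.*

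*Proof.* The first equation reads $z=\tau\sinh\alpha\,(1+\delta/\sinh^2\alpha)$, that is,
$$\delta\sinh\alpha=M\big(y+\varrho\log\sinh\alpha+\varrho\log(1+\delta/\sinh^2\alpha)\big).$$
Regard $\varrho$ and $y$ as independent small variables. The implicit function theorem applies uniformly in $\alpha\ge\alpha_0$ and gives $\delta$, hence $\sigma$. The second equation of (3.1) then gives the ratio $z/t$.

Eliminating $\tau$ yields
$$t-2M\log z=(z+2M\log z)\coth\alpha-M\log z\,\cosh\alpha/\sinh^3\alpha .$$
For large $z$, the right side has negative derivative on $\alpha\ge\alpha_0$ and tends to $z+2M\log z$. So $(t,z)$ determines $\alpha$ and $\tau$ smoothly, and a solution $\alpha\geq\alpha_0$ exists when $r\ge vt$ and $t\ge z+4M\log z+1$. In that case $\sinh^2\alpha\lesssim z$, so $\tau\gtrsim z^{1/2}$. ∎

To leading order the metric is $-d\tau^2+\tau^2(d\alpha^2+\sinh^2\alpha\,d\vartheta^2)$. Thus $\{\varrho=0\}$ is projective timelike infinity, with the point of zero velocity, where the black hole sits, removed.

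## 4 The stationary Klein-Gordon system

### 4.1 Setup

Write $m=-i\partial_\varphi$, $K=Ar-am$ and $K_+=K(r_+)$. On functions $e^{-i\omega t}w$, the operator $\Sigma(\Box-\mu^2)$ acts as
$$P(\omega)=\partial_r\Delta\partial_r-2iK\partial_r-iA+k^2\Delta+2kBr-\mathcal S,\qquad \mathcal S=-\Delta_{S^2}+a^2k^2\sin^2\theta .\tag{4.1}$$
As in Leaver's ansatz [Lea85], we put $w=e^{ikz}z^{i\eta-1}u$. A direct computation gives $Pw=e^{ikz}z^{i\eta-1}Lu$, where
$$L(\omega)=\partial_\sigma p\,\partial_\sigma-2ih\,\partial_\sigma+q-\mathcal S,\tag{4.2}$$
$$p=\sigma^2(1-\sigma),\qquad h=(2dk+B\sigma)(1-\sigma)-\frac{K_+\sigma^2}{2d},$$
$$q=2k(K_++Br_+)+(A^2-B^2)(1-\sigma)+\frac{\eta K_+\sigma}{d}-\sigma-ih'.$$

We let $L$ act on $\mathcal A=C^\infty([0,1]_\sigma\times S^2)$. Smoothness at $\sigma=1$ is regularity at the future horizon, and smoothness at $\sigma=0$ is the outgoing condition. We call $\omega\in\mathcal D$ a *mode frequency* if $L(\omega)$ has a kernel in $\mathcal A$. For $\operatorname{Im}\omega>0$ these are the frequencies of the finite-energy growing modes considered in [Shl14].

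**Theorem 4.1.**

1. *No mode frequency is real, and every mode frequency has speed less than $3/4$. For each $v_0>0$, only finitely many have speed at least $v_0$.*
2. *At every other $\omega\in\mathcal D$, the operator $L(\omega)$ is an isomorphism of $\mathcal A$. Its inverse is meromorphic for $\operatorname{Im}\omega>0$ and smooth in $\omega$ up to the real part of $\mathcal D$.*
3. *For real $|\omega|\ge\mu+\epsilon$ and all $i,j$, there is $N$ such that $\|\partial_\omega^iL(\omega)^{-1}f\|_{C^j}\lesssim|\omega|^N\|f\|_{C^N}$.*
4. *If $u\in\mathcal A$ vanishes at $\sigma=0$ and $Lu=0$ for $\sigma\le\sigma_1$, then $u=0$ for $\sigma\le\sigma_1$.*

The proof occupies the rest of this section.

### 4.2 The radial equation

Let $L_{m\lambda}$ be the operator (4.2) with $m$ an integer and $\mathcal S$ replaced by a number $\lambda$. Put $\nu=2+|\omega|+|m|+|\lambda|$. On an admissible set, the coefficients of $L_{m\lambda}$ are $O(\nu^2)$. We have
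$$E\,L_{m\lambda}u=(pEu')'+E(q-\lambda)u,\qquad E=e^{4idk/\sigma}\sigma^{-2iB}(1-\sigma)^{-iK_+/d}.\tag{4.3}$$
Since $|\operatorname{Im}B|\lesssim\operatorname{Im}k\lesssim1$ and $\operatorname{Im}K_+\ge0$,
$$|E(s')|\lesssim|E(s)|\quad\text{whenever $s'$ lies between $s$ and the nearer endpoint of }[0,1].\tag{4.4}$$
Differentiating $L_{m\lambda}u=f$ a total of $j$ times gives
$$pu^{(j+2)}+\big((j+1)p'-2ih\big)u^{(j+1)}=g_j,\qquad g_j=f^{(j)}+\sum_{i\le j}O(\nu^2)u^{(i)}.\tag{4.5}$$

**Lemma 4.1.** *Let $f\in C^\infty[0,1]$, $c\in\mathbb C$ and $0<s_0<1$. The equation $L_{m\lambda}u=f$ has exactly one solution in $C^\infty[0,s_0]$ with $u(0)=c$, and exactly one in $C^\infty[s_0,1]$ with $u(1)=c$. These solutions are continuous in $(\omega,\lambda,f)$, entire in $\lambda$, and holomorphic in $\omega$ for $\operatorname{Im}\omega>0$.*

*Proof.* We have $h(0)=2dk\ne0$, and $(j+1)p'(1)-2ih(1)=-(j+1)+iK_+/d$ has negative real part. So (4.5) determines the Taylor series at either endpoint from $c$.

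Subtracting the Taylor polynomial of degree $n$ at $0$ reduces the problem to one with $u,f\in\sigma^nL^\infty$, namely
$$u(\sigma)=\int_0^\sigma\frac1{pE}(s)\int_0^sE\,\big(f-(q-\lambda)u\big)\,ds'\,ds .$$
By (4.4), the operator acting on $u$ has norm $O(\nu^2/n^2)$ on $\sigma^nL^\infty(0,\tfrac12)$. It is a contraction for large $n$, which gives existence, uniqueness and the dependence on parameters. By uniqueness the resulting solution does not depend on $n$. Differentiating the equation shows that its order of differentiability at $0$ tends to infinity with $n$. The endpoint $1$ is treated in the same way. ∎

Let $W(\omega,m,\lambda)$ be the Wronskian at $\sigma=\frac12$ of the two solutions with $f=0$ and $c=1$. Matching by Cramer's rule gives an operator $\mathcal G(\omega,m,\lambda)$ on $C^\infty[0,1]$, with the same dependence on parameters, such that
$$L_{m\lambda}\,\mathcal G=W\cdot\mathrm{Id}.\tag{4.6}$$
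Hence $L_{m\lambda}$ is bijective if $W\neq0$, and it has a kernel if $W=0$.

**Lemma 4.2.** *Let $u\in C^\infty[0,1]$ solve $L_{m\lambda}u=f$. Let $I$ be $[0,s]$ or $[1-s,1]$, with $s\le\frac12$. Then*
$$\|u\|_{C^{j+1}(I)}\lesssim\nu^4\big(\|u\|_{C^j(I)}+\|f\|_{C^{j+1}}\big).$$

*Proof.* Equation (4.5) says that $(p^{j+1}Eu^{(j+1)})'=p^jEg_j$. Integrate from the endpoint and use (4.4). For $\sigma\ge\frac12$ this gives $|u^{(j+1)}(\sigma)|\lesssim\sup_{[\sigma,1]}|g_j|$. For $\sigma\le\frac12$ it gives
$$\sigma|u^{(j+1)}(\sigma)|\lesssim\sup_{[0,\sigma]}|g_j|.$$
This proves the claim except for $\sigma\le c\nu^{-2}$, where $c$ is a small constant. There $|h|\gtrsim1$. So (4.5), combined with the last bound at orders $j$ and $j+1$, yields
$$|u^{(j+1)}(\sigma)|\lesssim\sigma\sup_{[0,\sigma]}|g_{j+1}|+\sup_{[0,\sigma]}|g_j| .$$
The resulting term $\sigma\nu^2\sup|u^{(j+1)}|$ is absorbed on the left when $c$ is small. ∎

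We record two consequences. Taking $j=0$ and $s=c\nu^{-4}$, the mean value theorem gives
$$\sup_I|u|+\nu^{-4}\sup_I|u'|\lesssim|u(0)|+|u(1)|+\|f\|_{C^1}.\tag{4.7}$$
The inequality $\sup|u|\lesssim\epsilon\sup|u'|+\epsilon^{-1/2}\|u\|_{L^2}$ with $\epsilon=c\nu^{-4}$, followed by induction on $j$, gives
$$\|u\|_{C^j}\lesssim\nu^N\big(\|u\|_{L^2}+\|f\|_{C^{j+1}}\big).\tag{4.8}$$

### 4.3 Location of the modes

**Proposition 4.1.** *We have $W(\omega,m,\lambda)\ne0$ in each of the following cases:*

- *$\omega\in\mathcal D$ and $\lambda$ are real;*
- *$v(\omega)\ge3/4$ and $\lambda$ is an eigenvalue of $\mathcal S$.*

*Proof.* Suppose that $L_{m\lambda}u=0$ with $u\neq0$. By Lemma 4.1, $u(0)\ne0$ and $u(1)\ne0$. Let $w=e^{ikz}z^{i\eta-1}u$, $\xi=r-M$ and $\tilde w=\exp(-2i\int K/\Delta\,dr)\,w$. Then
$$(\Delta\tilde w')'+2iK\tilde w'+(iA+k^2\Delta+2kBr-\lambda)\tilde w=0 .$$
Near $\xi=d$, the function $\tilde w$ is $(\xi-d)^{-iK_+/d}$ times a non-vanishing analytic function. It continues analytically along the ray $\xi=d+is/k$, $s>0$, which lies in $\operatorname{Re}\xi\ge d$. On this ray it is $O(e^{-s}s^N)$ as $s\to\infty$. Indeed, the outgoing expansion of $w$ is valid in the sector $|\arg(-ik\xi)|<3\pi/2$ [Olv74, Ch. 7, §2], which contains both the ray and the positive real axis.

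The integral
$$F(x)=\int_{\text{ray}}e^{ikx\xi}\,\tilde w\,d\xi$$
is therefore holomorphic for $\operatorname{Re}x>-1$. By Watson's lemma, as $x\to+\infty$,
$$F=c\,e^{ikdx}x^{-1+iK_+/d}\big(1+O(1/x)\big),\qquad F'=\big(ikd+O(1/x)\big)F,\qquad c\ne0 .$$

We now integrate the equation for $\tilde w$ against $e^{ikx\xi}$. There is no boundary term, because $\Delta\tilde w$ and $\Delta\tilde w'+2iK\tilde w$ vanish at $\xi=d$. Integration by parts gives
$$((x^2-1)F')'-2i(Ax+B)F'+\big(-iA+k^2d^2(x^2-1)+2kK(M)x+2kBM-\lambda\big)F=0 .$$
On $x>1$, put $G=\exp\big(-i\int\frac{Ax+B}{x^2-1}dx\big)F$. Then $((x^2-1)G')'+VG=0$, where
$$V=\frac{(Ax+B)^2}{x^2-1}+k^2d^2(x^2-1)+2kK(M)x+2kBM-\lambda .$$

*Real frequencies.* Here $V$ is real, so $\operatorname{Im}((x^2-1)\bar GG')$ is constant. Its limits are $-\eta|F(1)|^2$ at $x=1$ and $kd|c|^2$ at infinity. Since $\eta=M(\omega+k)^2/k$ has the sign of $k$, this contradicts $c\ne0$.

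*Complex frequencies.* Let $0<\gamma<\pi$ and $\tanh\alpha\ge3/4$. Then $\coth\alpha\le4/3$, $\sinh^2\alpha\ge9/7$ and $e^{2\alpha}\ge7$.

Suppose that $H(\zeta)=c_0e^\zeta+\sum_{n\ge1}c_ne^{-n\zeta}$ with all $c_n\ge0$. Since $|\sin n\gamma|\le n\sin\gamma$, we have $\operatorname{Im}H\ge H'(\alpha)\sin\gamma$. If $c_0=0$, we also have $|\operatorname{Im}H|\le|H'(\alpha)|\sin\gamma$. Applying this three times gives
$$\operatorname{Im}\frac{e^{2\zeta}}{\sinh\zeta}>0,\qquad \operatorname{Im}\frac{e^{4\zeta}}{\sinh^3\zeta}\ge0,\qquad \Big|\operatorname{Im}\frac{e^{-4\zeta}}{\sinh^3\zeta}\Big|\le\frac8{49}\sin\gamma .$$
The first inequality says that $\operatorname{Im}\eta>0$. So $|G|\lesssim(x-1)^{\operatorname{Im}\eta/2}$ near $x=1$, while $G$ decays exponentially at infinity. Consequently
$$\int_1^\infty\Big(\frac Vk|G|^2-\frac{x^2-1}k|G'|^2\Big)dx=0.\tag{4.9}$$
By partial fractions,
$$\frac Vk=M^2\mu\left[\frac{e^{4\zeta}}{2(x-1)\sinh^3\zeta}-\frac{e^{-4\zeta}}{2(x+1)\sinh^3\zeta}+8\sinh\zeta+\frac6{\sinh\zeta}\right]+kd^2(x^2-1)+2K(M)x-\frac\lambda k .$$
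For a normalised eigenfunction $S$ we have $\lambda=\|\nabla S\|^2+a^2k^2\|S\sin\theta\|^2$, so $\operatorname{Im}(-\lambda/k)\ge-M^2\operatorname{Im}k$. Also $\operatorname{Im}K(M)\ge0$. Therefore
$$\frac{\operatorname{Im}(V/k)}{M^2\mu}\ge\cosh\alpha\sin\gamma\Big(7-\frac6{|\sinh\zeta|^2}\Big)-\frac2{49}\sin\gamma\ge\Big(\frac73-\frac2{49}\Big)\sin\gamma>0 .$$
As $\operatorname{Im}(-1/k)>0$, the imaginary part of (4.9) forces $G=0$, which again contradicts $c\neq0$. ∎

### 4.4 Estimates uniform in the angular momenta

For real functions $\Delta,V,g$ and a complex function $K$, we have the identity
$$\begin{aligned}2\operatorname{Re}\Big(g\bar w'\big[(\Delta w')'-2iKw'-Vw\big]\Big)={}&\Big(g(\Delta|w'|^2-V|w|^2)\Big)'\\&+(g\Delta'-g'\Delta+4g\operatorname{Im}K)|w'|^2+(gV)'|w|^2.\end{aligned}\tag{4.10}$$

**Proposition 4.2.** *Let $\omega$ range over a compact subset of $\mathcal D$, and suppose that $|m|\le\ell$ and $|\lambda-\ell(\ell+1)|\le c_0$. If $\ell$ is sufficiently large, then $\|u\|_{L^2}\lesssim\|L_{m\lambda}u\|_{L^2}$ for all $u\in C^\infty[0,1]$.*

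*Proof.* Put $\Lambda=\ell(\ell+1)$ and $f=L_{m\lambda}u$. For $\sigma\le\frac12$, the function $\tilde u=(1-\sigma)^{-iK_+/2d}u$ has modulus comparable to $|u|$, and
$$(p\tilde u')'-2i(2dk+B\sigma)(1-\sigma)\tilde u'-V\tilde u=O\big(|f|+(1+|m|\sigma)|\tilde u|\big),\qquad V=\Lambda-\frac{a^2m^2}\Delta.\tag{4.11}$$
On a small interval $[0,\sigma_1]$, independent of $m$ and $\ell$, we have
$$\sigma p'-p\ge\sigma^2/2,\qquad \operatorname{Im}(2dk+B\sigma)\ge0,\qquad V\ge\Lambda/2,\qquad (\sigma V)'\ge\Lambda/2 .$$
Apply (4.10) in the variable $\sigma$ with $g=\sigma$. Since $m^2\le\Lambda$, the error involving $|m|\sigma$ is absorbed after decreasing $\sigma_1$. For $\sigma_*\in[\sigma_1/4,\sigma_1/2]$ we obtain
$$\Lambda\int_0^{\sigma_*}|u|^2d\sigma\lesssim\Lambda|u(\sigma_*)|^2+\|u\|_{L^2}^2+\|f\|_{L^2}^2 .$$

On the bounded range of $r$ where $\sigma\ge\sigma_*$, the function $w=e^{ikz}z^{i\eta-1}u$ satisfies
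$$(\Delta w')'-2iKw'-\Lambda w=O(|f|+|w|).$$
Apply (4.10) with $g=r$. Here $r\Delta'-\Delta=r^2-a^2>0$ and $\operatorname{Im}K\ge0$, and the term at the horizon has the favourable sign. This gives the same bound for $\Lambda\int_{\sigma_*}^1|u|^2d\sigma$.

Finally, multiply (4.11) by $\chi^2\bar{\tilde u}$, where $\chi\in C_c^\infty(0,\sigma_1)$ equals $1$ on $[\sigma_1/4,\sigma_1/2]$. Since $V\ge\Lambda/2$, we get $\Lambda\|\chi\tilde u\|^2\lesssim\|u\|^2+\|f\|^2$. So $\sigma_*$ can be chosen with $\Lambda|u(\sigma_*)|^2\lesssim\|u\|^2+\|f\|^2$. Altogether $\Lambda\|u\|^2\lesssim\|u\|^2+\|f\|^2$, which proves the claim for large $\Lambda$. ∎

**Proposition 4.3.** *Let $\omega$ be real with $|\omega|\ge\mu+\epsilon$, and let $\lambda$ be an eigenvalue of $\mathcal S$ in the azimuthal sector $m$. Then $\sup|u|\lesssim\nu^N\|L_{m\lambda}u\|_{C^N}$ for all $u\in C^\infty[0,1]$.*

*Proof.* By complex conjugation we may take $\omega>0$. For bounded $\nu$, the claim follows from Proposition 4.1, (4.6) and compactness. So let $\nu$ be large, and put
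$$f=L_{m\lambda}u,\qquad X=\sup|u|,\qquad Y=\|f\|_{C^1}.$$
The function $R=\exp(-i\int K/\Delta\,dr)\,w$ satisfies $|R|=|u|/z$ and
$$(\Delta R')'+\frac{\mathcal R}\Delta R=\tilde f,\qquad |\tilde f|=|f|/z,$$
where
$$\mathcal R=\hat K^2-\Delta(\mu^2r^2+\lambda_1),\qquad \hat K=(r^2+a^2)\omega-am,\qquad \lambda_1=\lambda+a^2\mu^2-2am\omega .$$

*Step 1: the boundary values control $u$.* The quartic $\mathcal R$ is non-negative at $r_+$ and positive at infinity. The sum of its roots is $-2M\mu^2/k^2<0$, so they cannot all lie in $[r_+,\infty)$. Hence $\{r>r_+:\mathcal R<0\}$ is an interval or is empty. This is the absence of bound orbits with $\omega>\mu$ [Wil72].

Let $I$ be the range of $r$ where $c\nu^{-4}\le\sigma\le1-c\nu^{-4}$, and put $Z=|u(0)|+|u(1)|+Y$. By (4.7), $|u|\lesssim Z$ outside $I$, and $|R|+|R'|\lesssim\nu^NZ$ at both ends of $I$. Also $\int_Idr/\Delta\lesssim\log\nu$.

Where $\mathcal R\ge0$, the quantity $\mathcal E=|\Delta R'|^2+(1+\mathcal R)|R|^2$ obeys
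$$|\mathcal E'|\le\Big(\frac{|\mathcal R'|}{1+\mathcal R}+\frac1\Delta\Big)\mathcal E+2|\tilde f|\,\mathcal E^{1/2}.$$
The quartic has at most four intervals of monotonicity, so the bracket has integral $O(\log\nu)$. Each component of $I\cap\{\mathcal R\ge0\}$ contains an end of $I$, and Gronwall's inequality gives $|R|\lesssim\nu^NZ$ on it. On the remaining interval $(\Delta|R|')'\ge-|\tilde f|$ in the sense of distributions, and the maximum principle gives the same bound. Thus
$$X\lesssim\nu^{N_0}\big(|u(0)|+|u(1)|+Y\big)\tag{4.12}$$
for a fixed $N_0$. It therefore suffices to prove that, for every $n$,
$$|u(0)|^2+|u(1)|^2\lesssim\nu^{-n}X^2+XY+Y^2.\tag{4.13}$$

*Step 2: the flux.* The current $J=\operatorname{Im}(\bar R\Delta R')$ satisfies
$$\int|J'|\,dr\lesssim XY,\qquad J(r_+)=-\frac{K_+|u(1)|^2}{4d^2},\qquad J(\infty)=k|u(0)|^2 .$$
Let $\kappa\le Mr_+\mu$ be a small positive constant, to be fixed below. If $K_+\ge\kappa$, then (4.13) follows at once.

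*Step 3: the barrier.* Suppose that $K_+<\kappa$. Then $am\ge Mr_+\omega$. Since $a^2=r_+r_-$, this implies $|a|\omega\le(r_-/M)|m|$, where $r_-/M<1$. From $\lambda\ge\min_\theta(m^2/\sin^2\theta+a^2k^2\sin^2\theta)$ we obtain
$$\lambda_1\ge(|m|-|a|\omega)^2\gtrsim m^2\gtrsim\omega^2 .$$
It follows that $\lambda_1$ is comparable to $\nu$, with constants independent of $\kappa$.

Let $r_0$ be the zero of $\hat K$ in $(r_+,\infty)$ if $K_+<0$, and let $r_0=r_+$ otherwise. Then $r_0^2\lesssim\nu^{1/2}$. On $[r_0+\varepsilon,r_0+2\varepsilon]$ we have $\hat K^2\lesssim1+\varepsilon^2r_0^2\nu$ and $\Delta\gtrsim\varepsilon r_0^2$. So for a fixed small $\varepsilon$ and large $\nu$, we have $-\mathcal R/\Delta\ge\lambda_1/2$ on this interval. For a cutoff $\chi$ supported there, multiplication by $\chi^2\bar R$ gives
$$\int\chi^2\big(\Delta|R'|^2+\nu|R|^2\big)\lesssim\nu^{1/2}\int\chi'^2|R|^2+Y^2 .$$
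Each use of this inequality gains a factor $\nu^{-1/2}$. Iterating with nested cutoffs, we find a point $r_b$ of the interval at which
$$\Delta|R'|^2+\nu|R|^2\lesssim\nu^{-n}X^2+Y^2 .\tag{4.14}$$
The same bound holds for $|J(r_b)|$. By Step 2, this proves (4.13) for $u(0)$. It also proves it for $u(1)$ when $K_+\le-\kappa$.

*Step 4: the red-shift.* There remains $u(1)$ when $|K_+|<\kappa$. In this case $r_b-r_+\lesssim\kappa+\varepsilon$. By (4.1),
$$(\Delta w')'-2iKw'-Vw=O(|f|+\nu^{1/2}|w|),\qquad V=\lambda-k^2\Delta-2kBr .$$
Here $V(r_+)=\lambda_1+\mu^2r_+^2-2\omega K_+$ and $V'=O(\nu)$. So $V$ is comparable to $\nu$ on a fixed neighbourhood of $r_+$.

Apply (4.10) on $[r_+,r_b]$ with $g=e^{c_1r}$. First choose $c_1$ large, so that $(gV)'$ dominates the error $g\nu$. Then choose $\kappa$ and $\varepsilon$ small, so that $g\Delta'-g'\Delta\ge d\,g$ on $[r_+,r_b]$. We obtain $\nu|w(r_+)|^2\lesssim\nu|w(r_b)|^2+Y^2$, and (4.14) completes the proof of (4.13). ∎

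### 4.5 Proof of Theorem 4.1

Fix a compact set $\{\alpha_1\le\alpha\le\alpha_2\}\subset\mathcal D$ with $\tanh\alpha_1<3/4<\tanh\alpha_2$. On it, $\mathcal S$ differs from $-\Delta_{S^2}$ by an operator of norm at most some constant $c$.

In the sector $m$, the unperturbed eigenvalues $\ell(\ell+1)$, $\ell\ge|m|$, are simple and their gaps tend to infinity. By a Neumann series, for $\ell\ge\ell_0$ the circle of radius $2c+1$ about $\ell(\ell+1)$ encloses exactly one eigenvalue $\lambda_{m\ell}$ in that sector. Its Riesz projection $\Pi_{m\ell}$ has rank one and norm at most $2$. The integer $\ell_0$ does not depend on $m$, and we take it large enough for Proposition 4.2 to apply.

The rest of the spectrum defines a projection $\Pi_0$ of finite rank. All these projections are holomorphic in $\omega$. They are complete, because the spectral projections of a bounded perturbation of a self-adjoint operator with compact resolvent, simple eigenvalues and gaps tending to infinity are complete [Kat76, Theorem V.4.15a].

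The operator $L$ commutes with these projections. For $f\in\mathcal A$, the identity $\Pi_{m\ell}f=\lambda_{m\ell}^{-n}\Pi_{m\ell}\mathcal S^nf$ and elliptic regularity show that $\Pi_{m\ell}f$ decays rapidly in $\ell$, with all derivatives. By Proposition 4.2 and (4.8), the series $\sum L_{m\lambda_{m\ell}}^{-1}\Pi_{m\ell}f$ converges in $\mathcal A$, uniformly in $\omega$. It inverts $L$ on the range of $1-\Pi_0$.

On the range of $\Pi_0$ we substitute the matrix $\mathcal S$ for $\lambda$ in (4.6), in each of finitely many sectors. Putting $\mathcal S$ in triangular form shows that $L$ has a kernel exactly when $\det W(\omega,m,\mathcal S)=0$ for some $m$. Otherwise its inverse is $\mathcal G(\omega,m,\mathcal S)W(\omega,m,\mathcal S)^{-1}$. These determinants are continuous, and holomorphic for $\operatorname{Im}\omega>0$. By Proposition 4.1, they do not vanish on the real axis or where $v\ge3/4$. Since $\alpha_1$ and $\alpha_2$ are arbitrary, this proves (1), together with the invertibility and meromorphy in (2).

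The bounds just obtained are locally uniform away from the mode frequencies. The resolvent identity then gives smoothness in $\omega$ up to the real axis, with
$$\partial_\omega L^{-1}=-L^{-1}(\partial_\omega L)L^{-1}.$$
For real $\omega$, the operator $\mathcal S$ is self-adjoint, and its powers define the Sobolev norms on $S^2$ up to factors polynomial in $\omega$. So Proposition 4.3, (4.8) and Parseval's identity give (3) for $i=0$. The formula for $\partial_\omega L^{-1}$ gives the general case.

Finally, (4) follows from the uniqueness in Lemma 4.1, after applying the projections and triangularising $\mathcal S$ on the range of $\Pi_0$. ∎

## 5 Asymptotics of solutions

### 5.1 The peeling theorem

Let $\psi$ be a solution. Choose a smooth function $\chi(t)$ that vanishes near $t\le0$ and equals $1$ for $t\ge1$. Then $F=\Sigma(\Box-\mu^2)(\chi\psi)$ has compact support. Put $\hat F(\omega)=\int e^{i\omega t}F\,dt$ and
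$$u(\omega)=L(\omega)^{-1}\big(e^{-ikz}z^{1-i\eta}\hat F(\omega)\big),\qquad \Phi=kz-\omega t+\eta\log z .$$
By Theorem 4.1, $u$ is rapidly decreasing in $\mathcal A$, with all its $\omega$-derivatives, as $\omega\to\pm\infty$ along the real axis.

To each mode frequency $\omega_j$ we associate
$$\psi_j=-i\operatorname{Res}_{\omega=\omega_j}\big(z^{-1}e^{i\Phi}u\big).$$
This solves the Klein-Gordon equation and is $e^{-i\omega_jt}$ times a polynomial in $t$. We say that $\omega_j$ is *excited* if $u$ has a pole there. A change of $\chi$ alters $u$ by a holomorphic function that vanishes near $\sigma=0$. So neither $\psi_j$ nor the following *boundary data* depend on $\chi$:
$$b^0_\pm(\alpha,\vartheta)=\sqrt{\frac\mu{2\pi}}\;e^{\mp i\pi/4}\,u(\pm\mu\cosh\alpha)\big|_{\sigma=0},\qquad\alpha>0.\tag{5.1}$$

**Theorem 5.1.** *Let $|a|<M$, $\mu>0$ and $0<v_0<1$. Every solution decomposes as*
$$\psi=\sum_{v(\omega_j)\ge v_0}\psi_j+\psi_{\rm rad},$$
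*where the sum is finite and $\psi_{\rm rad}$ has the following properties.*

1. *In $\mathcal T$, for $\tau_0$ large,*
$$\psi_{\rm rad}=\varrho^{3/2}\big(e^{-i\mu/\varrho}b_++e^{i\mu/\varrho}b_-\big),\qquad b_\pm=\beta_\pm\big(\varrho,\varrho\log\tfrac1\varrho,\alpha,\vartheta\big).$$
*The functions $\beta_\pm(\varrho,y,\alpha,\vartheta)$ are smooth up to $\varrho=y=0$, and all their derivatives are $O(e^{-N\alpha})$ for every $N$.*
2. *With $x=My/\sinh^3\alpha$, we have $\beta_\pm(0,y,\alpha,\vartheta)=b^0_\pm\,(1+x)^{-1}(1-2x)^{-1/2}$.*
3. *In $\mathcal N$, the function $\psi_{\rm rad}$ and all its derivatives are $O(r^{-N})$ for every $N$.*

The term linear in $x$ cancels in (2). Taylor's formula therefore gives
$$b_\pm=b^0_\pm+\varrho\,b^1_\pm+\frac{3M^2b^0_\pm}{2\sinh^6\alpha}\,\varrho^2\log^2\varrho+O(\varrho^2\log\varrho).$$
So in the chart $(\varrho,\alpha,\vartheta)$ the amplitudes are $C^1$ up to the boundary, and they fail to be $C^2$ wherever $b^0_\pm\ne0$. Replacing $\tau$ by $\tau+s(\alpha,\vartheta)$ multiplies $b^0_\pm$ by $e^{\pm i\mu s}$. The boundary data are thus equivariant functions on $\mathrm{Ti}$, as in [BCH25, BH26].

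We begin the proof by choosing a contour. By Theorem 4.1, there is $v_1<v_0$ such that no mode frequency has speed in $[v_1,v_0)$. Fix $v_1<v_2<v_3<v_4<v_0$. Let $\Gamma\subset\mathcal D$ be a smooth simple curve from $-\infty$ to $+\infty$ that follows the real axis where $v(\omega)\ge v_2$, and otherwise stays in $\{v_1\le v(\omega)\le v_2\}$.

**Lemma 5.1.** *For $t\ge1$,*
$$\psi=\sum_{v(\omega_j)\ge v_0}\psi_j+\frac1{2\pi z}\int_\Gamma e^{i\Phi}u\,d\omega .$$

*Proof.* Both sides are smooth, so we may work in a fixed sector $m$ and pair with a test function supported in $r>r_+$.

Let $\operatorname{Im}\omega>0$ and $2Mr_+|\omega|\ge|am|$. Suppose that $Pw=G$, where $w$ is $C^2$ up to the horizon and decays exponentially with its derivatives. Multiply $w$ and $G$ by $\exp(-i\int K/\Delta\,dr)$ to obtain $R$ and $\tilde G$. Then
$$(\Delta R')'+\Delta_{S^2}R-\mu^2\Sigma R+\omega^2(\Sigma+2Mr)R+\frac{K^2}\Delta R=\tilde G .$$
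Multiply by $\bar\omega\bar R$, integrate, and take imaginary parts. There is no term at the horizon, because $\operatorname{Im}K_+>0$. Moreover,
$$\operatorname{Im}(\bar\omega K^2)=\operatorname{Im}\omega\,(4M^2r^2|\omega|^2-a^2m^2)\ge0 .$$
All terms on the left then have the same sign, and
$$\|R\|_{L^2}\lesssim\frac{\|\tilde G\|_{L^2}}{|\omega|\operatorname{Im}\omega}.\tag{5.2}$$

For $\operatorname{Im}\omega\ge c$ with $c$ large, the Laplace transform of $\chi\psi$ has the regularity and decay required above, and it solves $Pw=\hat F$. By (5.2) and analyticity it equals $e^{ikz}z^{i\eta-1}u(\omega)$. Thus $\chi\psi$ is the integral of $e^{i\Phi}u/2\pi z$ over the line $\operatorname{Im}\omega=c$.

It remains to justify moving the contour. Let $T(\omega)$ be the pairing of $e^{ikz}z^{i\eta-1}u(\omega)$ with the test function. For $|\operatorname{Re}\omega|$ large, $T$ is holomorphic in $0<\operatorname{Im}\omega\le c$ and continuous up to the real axis. It is $O(|\omega|^{-N})$ on the axis by Theorem 4.1, and $O(|\omega|^{-N}/\operatorname{Im}\omega)$ above it by (5.2).

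Apply the maximum principle to $(\omega-s-1)(\omega-s+1)T(\omega)$ on the rectangle $[s-1,s+1]+i[0,c]$. It shows that $T=O(|s|^{-N})$ on the segment $\operatorname{Re}\omega=s$. The residue theorem now gives the claim. ∎

Split the integral over $\Gamma$ with a smooth cutoff that vanishes for $v(\omega)\le v_2$ and equals $1$ for $v(\omega)\ge v_3$. We treat first the compactly supported part.

**Lemma 5.2.** *The part of the integral supported in $v(\omega)\le v_3$ is $O(z^{-N})$ in $\{z\ge v_4t,\ t\geq 1\}$, with all derivatives and for every $N$.*

*Proof.* On this compact arc, $\operatorname{Im}\omega\le v_3\operatorname{Im}k$ and $|\operatorname{Im}\eta|\lesssim\operatorname{Im}k$. Hence $\operatorname{Im}\Phi\gtrsim z\operatorname{Im}k$ for large $z$, and the integrand is exponentially small away from the real axis.

We have $\partial_\omega\Phi=z\omega/k-t+O(\log z)$. At the real points of the arc, $\omega/k\ge1/v_3>t/z$ with a uniform gap. So $|\partial_\omega\Phi|\gtrsim z$ at these points and near them. There we integrate by parts along $\Gamma$, using $|e^{i\Phi}|\le1$. ∎

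**Lemma 5.3.** *Let $U(\omega,\sigma,\vartheta)$ be smooth for $\omega\in\mathbb R$ and $0\le\sigma\le\frac12$. Assume that it is Schwartz in $\omega$ and vanishes for $|\omega|\le\mu+\epsilon$. Then $\frac1{2\pi z}\int_{\mathbb R}e^{i\Phi}U\,d\omega$ has properties (1)–(3) of Theorem 5.1, with $U$ in place of $u$ in (5.1).*

*Proof.* The phase is odd in $\omega$, so it suffices to treat $\omega=\mu\cosh\zeta$ with $\zeta$ real and bounded below by a positive constant. Put $s=\zeta-\alpha$. Substituting (3.1) gives the exact identity
$$\Phi=-\mu\tau-\mu\tau\Psi,\qquad \Psi=(\cosh s-1)(1+\delta Q),\qquad Q=1-\frac{1+\cosh\alpha\cosh\zeta}{\sinh\alpha\sinh\zeta}.$$
The function $Q$ is bounded with all its derivatives, and $Q=-2/\sinh^2\alpha$ at $s=0$. For small $\delta$ we have $|\partial_s\Psi|\ge\frac12|\sinh s|$. So $s=0$ is the only critical point, and it is uniformly non-degenerate. The integral equals $\varrho^{3/2}e^{-i\mu/\varrho}$ times
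$$\frac{\mu\,\varrho^{-1/2}}{2\pi\sinh\alpha\,(1+\delta/\sinh^2\alpha)}\int e^{-i\mu\Psi/\varrho}\,U\sinh\zeta\,ds.\tag{5.3}$$

Regard $\varrho,\delta,\sigma,\alpha,\vartheta$ as independent parameters. The amplitude $U\sinh\zeta$ is $O(e^{-N\zeta})$ with all derivatives. By stationary phase with parameters, the contribution of a neighbourhood of $s=0$ to (5.3) is smooth up to $\varrho=0$, with derivatives $O(e^{-N\alpha})$. Elsewhere, each integration by parts gains a factor $\varrho e^{-|s|}$. That contribution is therefore $O(\varrho^Ne^{-N\alpha})$ with all derivatives. Substituting $\delta$ and $\sigma$ from Lemma 3.1 proves (1).

At $\varrho=0$ we have $\delta/\sinh^2\alpha=x$ and $\partial_s^2\Psi|_{s=0}=1-2x$. The leading term of the stationary phase formula then gives (2).

In $\mathcal N$, the frequencies $\omega\ge z^{1/3}$ contribute $O(z^{-N})$, because $U$ is Schwartz. For $\omega\le2z^{1/3}$, we use $\omega/k-1\gtrsim\omega^{-2}$ and $\partial_\omega\eta=4M+O(\omega^{-2})$. They give
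$$\partial_\omega\Phi\ge z(\omega/k-1)-1-O(\omega^{-2}\log z)\gtrsim z\omega^{-2}.$$
The higher $\omega$-derivatives of $\Phi$ are $O(z\omega^{-2})$. Each integration by parts therefore gains $z^{-1/3}$, which proves (3). ∎

*Proof of Theorem 5.1.* Combine Lemmas 5.1–5.3. By Lemma 3.1, $z\ge v_4t$ in $\mathcal T$, and the same holds in $\mathcal N$ for large $z$. In $\mathcal T$ we have $z\gtrsim\tau e^\alpha$, and the derivatives of the chart are polynomially bounded in $z$. So the term estimated in Lemma 5.2, multiplied by $\varrho^{-3/2}e^{i\mu/\varrho}$, is flat at $\varrho=0$ and rapidly decreasing in $e^\alpha$. We include it in $\beta_+$. ∎

### 5.2 The critical speed

Let $v_*=v_*(M,a,\mu)$ be the largest speed of a mode frequency, with $v_*=0$ if there is none. By Theorem 4.1, the maximum is attained and $v_*<3/4$. For $a=0$, the estimate (5.2) shows that $v_*=0$. For each $a\ne0$, [Shl14] provides an open set of masses with a growing mode, and for these $v_*>0$.

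**Theorem 5.2.**

1. *If $v_0>v_*$, then every solution $\psi$ itself has properties (1)–(3) of Theorem 5.1.*
2. *For each mode frequency, the Cauchy data that do not excite it form a closed proper subspace.*
3. *For all but countably many $v\in(0,1)$, the following holds. If $\psi$ excites a mode frequency of speed greater than $v$, then*
$$\limsup_{t\to\infty}\frac1t\log\|\psi(t,vt,\cdot)\|_{L^2(S^2)}=\max_{\omega_j\ \mathrm{excited}}\operatorname{Im}(\omega_j-vk_j)>0 .$$

*In particular, for an open dense set of data, the solution is exponentially large along a sequence of times on all but countably many rays $r=vt$ with $0<v<v_*$.*

*Proof.* Part (1) is Theorem 5.1 with an empty sum.

For (2), the subspace is closed because $u$ depends continuously on the data. To see that it is proper, let $u_j(\sigma)S(\vartheta)$ be a separated element of $\ker L(\omega_j)$, with $\mathcal SS=\lambda S$. Let $S^*$ be an eigenfunction of $\mathcal S^*$ in the same sector, with eigenvalue $\bar\lambda$. The function $pE$ vanishes at both endpoints. So by (4.3), every $f$ in the range of $L(\omega_j)$ satisfies
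$$\int_0^1E\,u_j\,\langle f,S^*\rangle\,d\sigma=0 .$$
Hence some $f_0$ with compact support in $0<\sigma<1$ is not in the range.

Choose a smooth source $F_0$, compactly supported in $\{t<0,\ r>r_+\}$, such that $e^{-ikz}z^{1-i\eta}\hat F_0=f_0$ at $\omega=\omega_j$. The forward solution $\psi$ of $\Sigma(\Box-\mu^2)\psi=F_0$ is a solution in our sense for $t\ge0$, and $\psi-\chi\psi$ has compact support. Its function $u$ therefore differs by a holomorphic function from $L^{-1}(e^{-ikz}z^{1-i\eta}\hat F_0)$. The latter must have a pole at $\omega_j$, since $f_0$ is not in the range.

For (3), exclude the countably many $v$ for which two of the numbers $vk_j-\omega_j$ coincide. Apply Theorem 5.1 with $v_0<v$, so that $\psi_{\rm rad}=O(t^{-3/2})$ on the ray.

Suppose that $u$ has a pole of order $n_j+1$ at $\omega_j$. Its leading coefficient lies in $\ker L(\omega_j)$, so by Theorem 4.1(4) it has a non-zero trace $S_j$ at $\sigma=0$. On the ray, $t^{-1}\partial_\omega\Phi(\omega_j)\to v\omega_j/k_j-1$. This limit is non-zero because $\operatorname{Im}k_j>\operatorname{Im}\omega_j>0$. Hence
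$$\psi_j(t,vt,\cdot)=e^{i(vk_j-\omega_j)t}\,t^{\,n_j+i\eta_j-1}\big(c_jS_j+o(1)\big),\qquad c_j\ne0 .$$
Among these finitely many terms, keep those with the largest exponential rate, and then those with the largest power of $t$. The terms kept have distinct frequencies $\operatorname{Re}(vk_j-\omega_j)$. After division by their common growth factor, their sum therefore has positive mean square in $t$. This proves the formula. ∎

## 6 Reconstruction from the boundary

An observer outside the critical cone sees only a field that decays like $t^{-3/2}$. What this observer records nevertheless determines the instability inside the cone.

**Theorem 6.1.** *Let $I\subset(0,\infty)$ be a non-empty open interval, and let $\psi$ be a solution supported in $r\le r_1$ for $0\le t\le1$. The restriction of $b^0_+$ to $I\times S^2$ determines every $\psi_j$, and it determines $\psi$ on $\{t\ge1,\ r\ge r_1\}$.*

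*Proof.* By linearity, suppose that $b^0_+$ vanishes on $I\times S^2$. The function $\omega\mapsto u(\omega)|_{\sigma=0}$ is meromorphic in the upper half-plane and has zero boundary values on an interval. So it vanishes identically.

By Theorem 4.1(4), the leading coefficient of a pole of $u$ would have a non-zero trace. Hence $u$ has no poles and every $\psi_j$ vanishes. Since $Lu=0$ for $r\ge r_1$, the same statement shows that $u=0$ there. Lemma 5.1 concludes the proof. ∎

Data of compact support thus give boundary data that are analytic in $\alpha$. If we drop compact support and ask for smoothness only on the open exterior, the boundary data can be prescribed freely.

**Theorem 6.2.** *Let $b^0_\pm\in C^\infty((0,\infty)\times S^2)$ vanish for small $\alpha$, and assume that all their derivatives are $O(e^{-N\alpha})$ for every $N$. Then there is a smooth solution of the Klein-Gordon equation on $\{r>r_+\}$ that has properties (1)–(3) of Theorem 5.1 for every $v_0>0$, with these boundary data. It is $O(t^{-N})$ for every $N$ on compact subsets of $r>r_+$.*

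*Proof.* We solve the time-reversed problem and then reflect. The operator $P$ is unchanged under $(k,B)\mapsto(-k,-B)$. Let $L^-$ be the operator obtained from (4.2) by this substitution, which corresponds to the ansatz $e^{-ikz}z^{i(A-B)-1}u^-$.

Let $U_0(\omega,\vartheta)$ be Schwartz in $\omega\in\mathbb R$ and supported in $|\omega|\ge\mu+\epsilon$. Since $k\ne0$ on its support, the equation $L^-u^-=0$ has a formal power series solution in $\sigma$ with constant term $U_0$. Borel's lemma gives $u^-(\omega)\in\mathcal A$ with this Taylor series, Schwartz in $\omega$ and with the same support condition. As $L^-u^-$ is flat at $\sigma=0$, the function $f=e^{-2ikz}z^{-2iB}L^-u^-$ is also Schwartz in $\omega$ with values in $\mathcal A$. By Theorem 4.1,
$$\tilde\psi=\frac1{2\pi z}\int e^{-i\omega t}\Big(e^{-ikz}z^{i(A-B)}u^--e^{ikz}z^{i\eta}L^{-1}f\Big)d\omega$$
is a smooth solution of the Klein-Gordon equation.

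The reflection $(t_{BL},\varphi_{BL})\mapsto(-t_{BL},-\varphi_{BL})$ is an isometry of the exterior. With suitable constants of integration it reads
$$(t,\varphi)\mapsto\big(-t+4M\log z+O(\sigma),\ -\varphi+O(\sigma)\big),$$
where the remainders are smooth functions of $\sigma\in[0,1)$. Pull back $\tilde\psi$ by this map.

After the substitution $\omega\mapsto-\omega$, the first term takes the form treated in Lemma 5.3, with $U|_{\sigma=0}=U_0(-\omega,\theta,-\varphi)$. The second term has phase $\omega t+kz+(B-A)\log z$. For $t\ge0$ and $t+z$ large, the $\omega$-derivative of this phase is $\gtrsim t+z$, so the term is $O((t+z)^{-N})$ with all derivatives. Choosing $U_0$ according to (5.1) gives the prescribed data.

On compact ranges of $r$, both terms are Fourier transforms in $t$ of Schwartz functions, and so decay rapidly. ∎
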